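\documentclass{amsart}
\usepackage{amsthm,amssymb}

\title{The stable genera of Heegaard splittings in finite covers}
\author{Claude}
\date{Autonomous unpublished manuscript}
\theoremstyle{definition}
\newtheorem{Def}{Definition}
\theoremstyle{plain}
\newtheorem{Thm}[Def]{Theorem}
\newtheorem{Lem}[Def]{Lemma}
\newtheorem{Prop}[Def]{Proposition}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\area}{\operatorname{area}}
\newcommand{\genus}{\operatorname{genus}}

\begin{document}
\begin{abstract}
Takao constructed reducible $3$-manifolds with two Heegaard splittings of genus $2k$ whose stable genus is $3k$.
We show that a larger ratio occurs in every commensurability class of closed hyperbolic $3$-manifolds.
For each $\varepsilon>0$, every such manifold has finite covers with two splittings of arbitrarily large genus $k$ whose common stabilizations all have genus at least $(2-\varepsilon)k$, even when isotopies may interchange the handlebodies.
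They are the standard splittings of two fibrations.
In the opposite direction, we show that any two given splittings of equal genus lift to isotopic splittings of some finite cover.
\end{abstract}
\maketitle

\section{Introduction}

A {\it Heegaard splitting} of genus $g$ divides a closed, connected, oriented $3$-manifold into two handlebodies of genus $g$.
Their common boundary is the {\it Heegaard surface}.
We call two splittings {\it isotopic} when their Heegaard surfaces are ambient isotopic, so the handlebodies may be interchanged.
Adding finitely many trivial handles to the surface, possibly none, produces a {\it stabilization}.
Reidemeister \cite{reidemeister} and Singer \cite{singer} showed that two splittings of one manifold always have isotopic stabilizations.
The least genus at which this happens is their {\it stable genus}.

For splittings of genera $p\leq q$, the {\it Stabilization Conjecture} predicted a stable genus of at most $q+1$.
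Hass, Thompson and Thurston \cite{hass} disproved the version in which isotopies must preserve the order of the handlebodies, and their examples have stable genus $p+q$ in that sense.
For manifolds with boundary, values near $p+q$ appear in \cite{johnson1}, \cite{bachman} and \cite{mossessian}.
For closed manifolds and the notion of isotopy used here, counterexamples were found by Johnson \cite{johnson2} and Bachman \cite{bachman}.
Takao \cite{takao1} improved Johnson's examples to two splittings of genus $2k$ with stable genus $3k$.
This ratio $3/2$ is the largest that we know of in the literature for that setting.
From above, Johnson \cite{johnson3} gave the bound $\frac32q+2p-1$, and Takao \cite{takao2} conjectured the bound $p+q$.

All of these counterexamples are built for the purpose, by gluing pieces with very complicated maps.
They leave open whether the phenomenon is a rare one, and whether it occurs among splittings that arise naturally.
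We show that it occurs virtually in every closed hyperbolic manifold, and with asymptotically the largest size that the conjectured bound allows.

\begin{Thm}\label{main}
Let $M$ be a closed hyperbolic $3$-manifold, let $\varepsilon>0$, and let $\rho\geq1$ be rational.
Then $M$ has finite covers with two Heegaard splittings of arbitrarily large genera $p$ and $q=\rho(p-3)+3$ such that:
\begin{enumerate}
\item Their stable genus is at least $(1-\varepsilon)(p+q)$.
\item The Heegaard genus of the cover is at least $(1-\varepsilon)p$.
\end{enumerate}
Each of the two is the standard splitting of a fibration over the circle.
\end{Thm}

For $\rho=1$ we obtain two splittings of the same, nearly minimal, genus $k$ whose stable genus is at least $(2-2\varepsilon)k$.
In particular, the Stabilization Conjecture fails in every commensurability class, including the arithmetic ones.
In no such class can the conjectured bound be lowered to $c(p+q)$ with $c<1$, even for a prescribed ratio of the genera.
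We do not settle whether $p+q$ is an upper bound.

The proof makes no use of Hempel distance or of complicated gluings.
We take $(\Z/n)^2$-covers of a manifold with two fibrations.
Seen from far away, such a cover is a square torus, and a surface of genus $O(n)$ is a curve on it.
The genus of the surface is bounded below by the length of the curve measured in the Thurston norm.
Our two splittings sweep out the torus by vertical and by horizontal bands.
A deformation from one sweep-out to the other must pass through a curve that crosses the torus twice in each direction.

The splittings in Theorem \ref{main} are new at each level of the tower, rather than lifts of a fixed pair.
For a fixed pair, a cover can remove the need for stabilization altogether.

\begin{Thm}\label{lift}
Let $M$ be a closed $3$-manifold whose fundamental group is not free, with two Heegaard splittings of genera $p\leq q$.
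In some finite cover, the lift of the second is isotopic to a stabilization of the lift of the first.
If $p=q$, the lifts are isotopic.
\end{Thm}

The excluded manifolds are $S^3$ and the connected sums of copies of $S^1\times S^2$, all of whose splittings are standard.

The idea of replacing a two-parameter family of Heegaard surfaces by harmonic maps is due to Hass, Thompson and Thurston \cite{hass}.
Following a label through such a family is also the method of \cite{johnson2} and \cite{takao1}.
Our compactness and calibration arguments are of a kind familiar from the homogenization of perimeters.
The covers are supplied by the work of Kahn and Markovic, Haglund and Wise, and Agol.
Theorem \ref{lift} uses a lemma of Frohman \cite{frohman}, and Lackenby's study of cyclic covers \cite{lackenby} is its closest antecedent.

\section{Heegaard splittings}

Let $X$ be a closed Riemannian $3$-manifold.
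We specify an {\it ordered} splitting of $X$ by naming one handlebody $H$.
We say that $H$ is {\it $\delta$-small} if its volume and the area of $\partial H$ are less than $\delta$.
It is {\it $\delta$-large} if the other handlebody is $\delta$-small.

A {\it sweep-out} is an increasing family of handlebodies $H_s$, $0<s<1$, isotopic to $H$.
We require that they shrink to a spine, as its regular neighborhoods, when $s\to0$, and that their complements do the same when $s\to1$.
Thus $H_s$ is $\delta$-small for $s$ near $0$ and $\delta$-large for $s$ near $1$.
The following standard fact is also the starting point in \cite{hass}.

\begin{Lem}\label{family}
Let $\{H_s\}$ and $\{G_s\}$ be sweep-outs for isotopic ordered splittings, and let $\delta>0$.
There are $s_0>0$ and a family of handlebodies $H_{\tau,s}$, for $(\tau,s)\in[0,1]\times[s_0,1-s_0]$, such that $H_{0,s}=H_s$ and $H_{1,s}=G_s$, every $H_{\tau,s_0}$ is $\delta$-small, and every $H_{\tau,1-s_0}$ is $\delta$-large.
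\end{Lem}

\begin{proof}
The isotopy carries $\{H_s\}$ to a sweep-out for the second splitting.
Two spines of a handlebody are related by isotopies and edge slides, and arbitrarily thin regular neighborhoods can follow these moves.
After the two ends have been matched in this way, the product structures on the region between them are isotopic.
\end{proof}

Suppose $\alpha:X\to S^1$ is a fibration with connected fiber of genus $g$.
Two fibers cut $X$ into two products.
Remove a vertical tube from each product and give it to the other.
The result is the {\it standard splitting} of $\alpha$, and it has genus $2g+1$.

\begin{Lem}\label{bundle}
Suppose every fiber has area at most $A$.
Any stabilization of the standard splitting, in either order, has a sweep-out with the following properties.
Each $\partial H_s$ has area at most $2A+1$.
Each $H_s$ differs by a set of volume less than $1$ from the preimage under $\alpha$ of an arc of $S^1$.
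\end{Lem}

\begin{proof}
Let the arc grow from a very short one to the complement of a very short one, keeping the two tubes and the stabilizing handles very thin.
Before this, grow a thin collar of a punctured fiber out of a spine of that punctured fiber.
Finish by the reverse process for the complementary handlebody.
\end{proof}

\section{Lifting Heegaard splittings}

This section proves Theorem \ref{lift} and is independent of the later ones.
A splitting of genus $g$ lifts to a splitting of genus $d(g-1)+1$ in a cover of degree $d$.
One stabilization lifts to $d$ stabilizations.
We use three consequences of geometrization and of the work of Agol and Wise; see \cite{afw}.
The fundamental group of a closed $3$-manifold is residually finite.
An irreducible one has universal cover $S^3$ or $\R^3$.
If the group is infinite, some finite cover has positive first Betti number.

\begin{Lem}\label{stabilized}
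If $\pi_1(M)$ is not free, every Heegaard splitting of $M$ lifts to a splitting with a trivial handle in some finite cover.
\end{Lem}

\begin{proof}
By Haken's lemma, the splitting is a connected sum of splittings of the prime summands.
A finite cover of one summand induces a finite cover of $M$.
So we may assume that $M$ is irreducible and is not $S^3$.
If $\pi_1(M)$ is finite, the lift to $S^3$ has positive genus, and Waldhausen's theorem \cite{waldhausen} applies.

Otherwise, the preimage of a spine in the universal cover $\R^3$ contains a circle, since $\pi_1(M)$ is not free.
This circle lies in a ball, which embeds in some finite cover by residual finiteness.
Frohman's lemma \cite{frohman} says that a splitting of an irreducible manifold is reducible if a circle of a spine lies in a ball.
A reducible splitting of an irreducible manifold has a trivial handle \cite{waldhausen}.
\end{proof}

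A Morse function with $c_i$ critical points of index $i$ determines an ordered splitting of genus
$$1+\tfrac12(c_1+c_2-c_0-c_3).$$
Along a generic path of functions, this splitting changes only by adding or removing a trivial handle, at births and deaths of pairs of indices $1$ and $2$; see \cite{laudenbach}.
Hence the stable genus of the two ends is at most the largest genus along the path.

\begin{proof}[Proof of Theorem \ref{lift}]
If $\pi_1(M)$ is finite, use the cover $S^3$.
Otherwise, replace $M$ by a finite cover in which both splittings have a trivial handle and there is a map $\alpha:M\to\R/\Z$ that is surjective on fundamental groups.
We still write $p\leq q$ for the genera.
Remove one trivial handle from each splitting, and represent the results by Morse functions $f$ and $g$.

Let $M_n$ be the $n$-fold cyclic cover, with lifted map $\alpha_n:M_n\to\R/n\Z$.
It is divided into $n$ blocks $\alpha_n^{-1}([j,j+1))$, each of which maps bijectively to $M$.
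Choose a smooth function $\theta$ supported in $(-1,1)$ whose integer translates sum to $1$.
On $M_n$ consider
$$h=f+\Bigl(\sum_{j=1}^n t_j\,\theta(\alpha_n-j)\Bigr)(g-f),$$
and raise $t_1,\dots,t_n$ from $0$ to $1$, one after another.

At each moment, $h$ equals $f$ or $g$ on all but at most three blocks.
On the $j$th block it depends only on $(t_j,t_{j+1})$, which lies on the boundary of the unit square.
So only four paths of functions on a block ever occur, and they do not depend on $n$.
Add the same small generic function to $f$ and $g$, so that these four paths are generic.
Then the number of critical points in a block is bounded independently of $n$.
Therefore the genus along the whole path is at most $n(q-2)+1+C$, with $C$ independent of $n$.

For $n\geq C$, the lifts of $f$ and $g$ thus have a common stabilization of genus $n(q-1)+1$.
By uniqueness of stabilization, it is the lift of the second of the original splittings, and it is a stabilization of the lift of the first.
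\end{proof}

\section{Harmonic sweep-outs}

An arbitrary Heegaard surface may have enormous area.
We will replace it by a map whose area is bounded by its genus, while keeping track of the region that it encloses.
Areas and lengths of maps are counted with multiplicity.

\begin{Def}
Let $U$ be a closed oriented surface and $h:U\to X$ a smooth map.
We say that $h$ {\it bounds} an integrable function $u:X\to\Z$ if
$$\int_X u\,d\omega=\int_U h^*\omega$$
for every smooth $2$-form $\omega$ on $X$.
\end{Def}

In this case $u$ has total variation at most $\area(h)$.
We refer to \cite{afp} for functions of bounded variation.

\begin{Lem}\label{harmonic}
Let $X$ be a closed hyperbolic $3$-manifold, and let $H$ be a handlebody of a splitting of genus $g$.
For $0\leq\sigma\leq1$ there are smooth maps $h_\sigma:\partial H\to X$, bounding functions $u_\sigma$, such that:
\begin{enumerate}
\item $u_0$ is the indicator function of $H$.
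\item $\area(h_\sigma)\leq\area(\partial H)$ for all $\sigma$, and $\area(h_1)\leq4\pi(g-1)$.
\item $u_\sigma$ varies continuously in $L^1(X)$ with $\sigma$ and with $H$.
\item If $H$ is $\delta$-small, every $u_\sigma$ is close to $0$ in $L^1(X)$. If $H$ is $\delta$-large, every $u_\sigma$ is close to $1$. For fixed $X$, the error tends to zero with $\delta$.
\end{enumerate}
\end{Lem}

\begin{proof}
Give $\partial H$ the induced conformal structure, and let $h_0$ be the inclusion.
It is surjective on fundamental groups.
So it is homotopic to a unique harmonic map $h_1$, which minimizes energy in its homotopy class and depends continuously on the conformal structure \cite{eells}, \cite{hartman}, \cite{lemaire}.
A harmonic map from a surface of genus $g$ to a manifold of curvature $-1$ has area at most $4\pi(g-1)$; see \cite{hass}.

Let $h_\sigma$ be the geodesic homotopy, defined equivariantly in $\mathbb{H}^3$.
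Energy is convex along it and is at least the area.
The energy of the conformal map $h_0$ equals its area.
This gives (2).

Define $u_\sigma$ by adding to the indicator function of $H$ the local degree of the homotopy on $\partial H\times[0,\sigma]$.
By Stokes' theorem, $h_\sigma$ bounds $u_\sigma$.
A small change of $H$ or $\sigma$ changes $u_\sigma$ by the local degree of a homotopy of small volume, which gives (3).

In (4), every $u_\sigma$ has total variation less than $\delta$.
By the Poincar\'e inequality it is close to a constant, which we may take to be an integer.
This integer is independent of $\sigma$ by (3), and (1) determines it.
\end{proof}

\section{The Thurston norm}

For a closed hyperbolic $3$-manifold $X$, let $\|\cdot\|$ denote the Thurston norm on $H^1(X;\R)\cong H_2(X;\R)$.
The classes of fibrations are the integral points of a union of open cones, and the norm of such a class is $-\chi$ of its fiber \cite{thurston}.
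Gabai \cite{gabai} proved that the norm is multiplied by the degree under pull-back to a finite cover.
He also proved that it can be computed with singular surfaces.
That is, a map from a closed oriented surface $S$ represents a class of norm at most $\chi_-(S)$, the sum of $-\chi$ over the components other than spheres.

We need a version of the last fact for surfaces with boundary.
The genus of a disconnected surface means the sum of the genera of its components.

\begin{Lem}\label{calibration}
Let $\omega$ be a closed $2$-form on $X$ with $|\int_X\xi\wedge\omega|\leq\|\xi\|$ for all $\xi\in H^1(X;\R)$.
There is a constant $C$ such that every smooth map $h:R\to X$ from a compact oriented surface satisfies
$$\Bigl|\int_Rh^*\omega\Bigr|\leq2\genus(R)+C\ell,$$
where $\ell$ is the length of $h|_{\partial R}$.
\end{Lem}

\begin{proof}
We close up the surface at a cost of $O(\ell)$ in both genus and area.
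A boundary curve shorter than the injectivity radius bounds a disk whose area is at most a constant times its length.
Cap off these curves.
There are $O(\ell)$ remaining curves.
Homotope them to edge loops of a fixed triangulation, with $O(\ell)$ edges in all, through annuli of total area $O(\ell)$.

The sum of these loops is null-homologous.
The simplicial boundary map has a linear section over its image, because that image is a finitely generated free abelian group.
So the sum bounds an integral chain of $O(\ell)$ triangles.
Add these triangles as disjoint disks, oriented so that every edge is now traversed equally often in the two directions.
Glue the boundary edges in oppositely oriented pairs.
Each gluing raises the genus by at most one.

We obtain a map of a closed oriented surface $S$ of genus at most $\genus(R)+O(\ell)$.
The integrals of $\omega$ over $S$ and $R$ differ by $O(\ell)$.
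The former is at most $\|[S]\|\leq2\genus(S)$ in absolute value.
\end{proof}

Next we find two fibrations on whose span the norm is almost an $\ell^1$ norm.

\begin{Prop}\label{classes}
Let $M$ be a closed hyperbolic $3$-manifold, let $0<\lambda<1$, and let $\rho\geq1$ be rational.
There is a finite cover $X$ with fibered classes $a,b\in H^1(X;\Z)$ such that $(a,b):\pi_1(X)\to\Z^2$ is surjective, $\|b\|=\rho\|a\|$, and
\begin{equation}\label{ell1}
\|xa+yb\|\geq\lambda\bigl(|x|\,\|a\|+|y|\,\|b\|\bigr)\qquad\text{for all }x,y\in\R.
\end{equation}
\end{Prop}

\begin{proof}
By Agol \cite{agol2}, we may pass to a cover and assume that $\pi_1(M)$ is compact special.
Then each quasiconvex subgroup is a retract of a subgroup of finite index \cite{haglund}.
By Kahn and Markovic \cite{kahn}, $\pi_1(M)$ contains a quasi-Fuchsian subgroup isomorphic to $\pi_1(R)$ for a closed oriented surface $R$.
By Klein's combination theorem, this subgroup and a distant conjugate generate a quasiconvex free product; see also \cite{gitik}.
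So there are a finite cover $M'$ and maps
$$R\vee R\longrightarrow M'\longrightarrow R\vee R$$
whose composite is homotopic to the identity.

Let $a_0,b_0$ be the images in $H_2(M')$ of the two fundamental classes.
Their norms are at most $|\chi(R)|$.
Suppose a surface $S$ represents $xa_0+yb_0$, where $x$ and $y$ are integers.
Map it to two copies of $R$ joined by an arc, and compress it along the preimage of a regular point of the arc.
This does not increase $\chi_-$.
It leaves two surfaces that map to the copies of $R$ with degrees $x$ and $y$.
Kneser's inequality gives $\chi_-(S)\geq(|x|+|y|)\,|\chi(R)|$.
Thus $a_0,b_0$ satisfy \eqref{ell1} with constant $1$.

Agol's fibering theorem \cite{agol1} applies to special groups.
It says that any nonzero integral class pulls back, in some finite cover, to the closure of a fibered cone.
Apply it to $a_0$ and then to $b_0$.
Inequality \eqref{ell1} is preserved by covers, and a small perturbation changes its constant only slightly.
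So we obtain rational classes $a,b$ in fibered cones that satisfy \eqref{ell1} with constant $\lambda$.
Rescale them by positive rational numbers so that they are integral and $\|b\|=\rho\|a\|$.

The classes are independent, so the image of $(a,b)$ contains $m\Z^2$ for some $m\geq1$.
Pass to the cover corresponding to $m\Z^2$ and divide both classes by $m$.
\end{proof}

\section{Rescaling the covers}\label{Rescaling}

From now on, $X$ is a closed hyperbolic $3$-manifold with fibrations $\alpha,\beta:X\to\R/\Z$.
We assume that their classes $a,b$ define a surjection $\pi_1(X)\to\Z^2$ and satisfy \eqref{ell1} for some $\lambda>0$.
Let $X_n$ be the cover corresponding to $n\Z^2$, with lifted map
$$\Phi_n=(\alpha_n,\beta_n):X_n\longrightarrow\R^2/n\Z^2.$$
Both $\alpha_n$ and $\beta_n$ are fibrations.
Their fibers are connected $n$-fold covers of the fibers of $\alpha$ and $\beta$.
Their standard splittings $\Sigma_n$ and $T_n$ therefore have genera
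\begin{equation}\label{genera}
n\|a\|+3\qquad\text{and}\qquad n\|b\|+3.
\end{equation}

For $v\in(\Z/n)^2$, put $\Delta_v=\Phi_n^{-1}(v+[0,1)^2)$.
Each $\Delta_v$ maps bijectively to $X$.
Let $\T=\R^2/\Z^2$, with coordinates $x$ and $y$.
For $u\in L^1(X_n)$, define $\bar u\in L^1(\T)$ to be constant on each square $\frac1n(v+[0,1)^2)$, with value the mean $u_v$ of $u$ over $\Delta_v$.
The map $u\mapsto\bar u$ is continuous.
For a function $w$ on $\T$, let $V_x(w)$ and $V_y(w)$ be the total masses of the measures $\partial_xw$ and $\partial_yw$.

The following is the promised estimate of genus by length.

\begin{Prop}\label{limit}
Fix constants $C_0$ and $\gamma$.
For infinitely many $n$, suppose $h_n:U_n\to X_n$ bounds $u_n$, where $\area(h_n)\leq C_0n$ and $\genus(U_n)\leq\gamma n$.
After adding an integer to each $u_n$ and passing to a subsequence, $\bar u_n$ converges in $L^1(\T)$ to an integer-valued function $w$ with
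$$\lambda\bigl(\|a\|V_x(w)+\|b\|V_y(w)\bigr)\leq2\gamma.$$
\end{Prop}

\begin{proof}
We drop the index $n$ from $U_n$, $h_n$ and $u_n$.
The implied constants below are independent of $n$.

In the $\Z^2$-cover of $X$, choose a bounded connected smooth domain containing a fundamental domain $\Delta_0$ and its four neighbors.
Apply the Poincar\'e inequality on its translates, which have bounded overlap.
Since $u$ has total variation at most $C_0n$, this gives
\begin{equation}\label{poincare}
\sum_v\int_{\Delta_v}|u-u_v|\;+\sum_{v,v'\text{ adjacent}}|u_v-u_{v'}|=O(n).
\end{equation}
By the second sum, the functions $\bar u$ have uniformly bounded variation on $\T$.
Add an integer so that $\bar u$ has mean in $[0,1)$.
This does not affect the condition that $h$ bounds $u$.
Then a subsequence of the functions $\bar u$ converges in $L^1$ to some $w$ of bounded variation.
By the first sum, the integral over $\T$ of the distance from $\bar u$ to $\Z$ is $O(1/n)$.
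So $w$ is integer-valued.

Let $(A_i,B_i)$, for $1\leq i\leq4$, be the four pairs $\lambda(\pm\|a\|,\pm\|b\|)$.
By \eqref{ell1}, the functional $xa+yb\mapsto xA_i+yB_i$ is bounded by the Thurston norm.
Extend it to $H^1(X;\R)$ by the Hahn--Banach theorem.
Poincar\'e duality represents the extension by a closed $2$-form $\omega_i$ that satisfies the hypothesis of Lemma \ref{calibration} and has
$$\int_Xd\alpha\wedge\omega_i=A_i,\qquad\int_Xd\beta\wedge\omega_i=B_i.$$
We use the same symbols for the lifted forms.

Let $\eta_1,\dots,\eta_4:\T\to[0,1]$ be smooth functions with disjoint supports.
Put $\zeta_i=\eta_i\circ(\Phi_n/n)$.
Because $h$ bounds $u$ and $\omega_i$ is closed,
$$\int_Uh^*(\zeta_i\omega_i)=\frac1n\sum_v\int_{\Delta_v}u\,\bigl(\partial_x\eta_i\,d\alpha+\partial_y\eta_i\,d\beta\bigr)\wedge\omega_i,$$
where the derivatives of $\eta_i$ are evaluated at $\Phi_n/n$.
Replacing $u$ by $u_v$ changes the right side by $O(1)$, by \eqref{poincare}.
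The derivatives of $\eta_i$ vary by $O(1/n)$ on each $\Delta_v$, and $\sum_v|u_v|=O(n^2)$.
So replacing these derivatives by their means over the corresponding square also causes an error of $O(1)$.
Hence
\begin{equation}\label{stokes}
\int_Uh^*(\zeta_i\omega_i)=n\int_{\T}\bar u\,(A_i\partial_x\eta_i+B_i\partial_y\eta_i)+O(1).
\end{equation}

Now we bound the left side by the genus.
For almost every $t\in(0,1)$, the sets $R_i(t)=\{\zeta_i\circ h\geq t\}$ are four disjoint subsurfaces of $U$.
Their genera therefore sum to at most $\genus(U)$.
Let $\ell_i(t)$ be the length of $h|_{\partial R_i(t)}$.
Since $|d\zeta_i|=O(1/n)$, the coarea formula gives
$$\int_0^1\ell_i(t)\,dt\leq\sup|d\zeta_i|\cdot\area(h)=O(1).$$
Apply Lemma \ref{calibration} to each $R_i(t)$, after projecting to $X$.
We obtain
$$\sum_i\int_Uh^*(\zeta_i\omega_i)=\int_0^1\sum_i\Bigl(\int_{R_i(t)}h^*\omega_i\Bigr)dt\leq2\genus(U)+O(1).$$
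Combine this with \eqref{stokes}, divide by $n$, and pass to the limit:
$$-\sum_i\int_{\T}\eta_i\,(A_i\,\partial_xw+B_i\,\partial_yw)\leq2\gamma.$$

Finally, partition $\T$ into four Borel sets on each of which both $\partial_xw$ and $\partial_yw$ have constant sign.
Approximate these sets from inside by compact sets.
Let $\eta_i$ equal $1$ on the compact set where the signs are opposite to those of $(A_i,B_i)$, and be supported very near it.
The left side then approaches $\lambda(\|a\|V_x(w)+\|b\|V_y(w))$.
\end{proof}

\section{Functions on the torus}

This section contains the obstruction that separates the two sweep-outs.
Fix $0<c<1$ and $K\geq2$, and consider the following sets of integer-valued functions on $\T$:
$$\mathcal{X}=\{w\mid V_x(w)\leq2-c,\ V_y(w)\leq K\},\qquad\mathcal{Y}=\{w\mid V_y(w)\leq2-c,\ V_x(w)\leq K\}.$$
Both are closed in $L^1(\T)$, invariant under adding integers, and compact modulo this operation.
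Write $\mathcal{X}^\delta$ and $\mathcal{Y}^\delta$ for their open $\delta$-neighborhoods.

\begin{Lem}\label{background}
For small $\delta>0$, there is a locally constant function $m:\mathcal{X}^\delta\cap\mathcal{Y}^\delta\to\Z$ that equals $j$ on the $\delta$-ball about the constant function $j$, for each integer $j$.
\end{Lem}

\begin{proof}
The quantity $V_x(w)$ is the integral of the variations of $w$ on the horizontal circles.
A nonconstant integer-valued function on a circle has variation at least $2$.
So each $w\in\mathcal{X}$ is constant on every circle of a family of horizontal circles of measure at least $c/2$.
The same holds for $\mathcal{Y}$ and vertical circles.

Suppose $w\in\mathcal{X}\cap\mathcal{Y}$.
Every horizontal circle meets every vertical one.
By Fubini's theorem, $w$ takes a single value $m(w)$ on almost all circles of both families.
If $m(w)\neq m(w')$, then $w$ and $w'$ differ where the horizontal family of $w$ meets the vertical family of $w'$.
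So their distance in $L^1$ is at least $c^2/4$.

It follows that $m$ extends to a locally constant function on the $c^2/16$-neighborhood of $\mathcal{X}\cap\mathcal{Y}$.
By compactness, this neighborhood contains $\mathcal{X}^\delta\cap\mathcal{Y}^\delta$ when $\delta$ is small.
\end{proof}

\begin{Lem}\label{square}
For such $\delta$, there is no continuous map from a rectangle to $\mathcal{X}^\delta\cup\mathcal{Y}^\delta$ with all of the following properties:
\begin{enumerate}
\item The bottom side maps into the $\delta$-ball about $0$, and the top side into the $\delta$-ball about $1$.
\item The left side maps into $\mathcal{Y}^\delta$, and the right side into $\mathcal{X}^\delta$.
\end{enumerate}
\end{Lem}

\begin{proof}
The preimages $O_x$ and $O_y$ of $\mathcal{X}^\delta$ and $\mathcal{Y}^\delta$ would be open sets covering the rectangle.
The two left corners are joined in $O_y$ by the left side, and in $O_x$ by the other three sides.
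A rectangle has trivial first homology.
So, by the Mayer--Vietoris sequence, the corners are joined by a path in $O_x\cap O_y$.
The function $m$ is constant along this path, but its values at the ends are $0$ and $1$.
\end{proof}

\section{The main theorem}

We can now estimate the stable genus of the two standard splittings.
Together with Proposition \ref{classes} and the genera \eqref{genera}, the following gives Theorem \ref{main}, on taking $1-\varepsilon<\lambda<1$ and $n$ large.

\begin{Thm}\label{precise}
Let $X$, $a$, $b$ and $\lambda$ be as in Section \ref{Rescaling}, with $\|a\|\leq\|b\|$.
Let $k_n$ be the stable genus of $\Sigma_n$ and $T_n$, and let $g_n$ be the Heegaard genus of $X_n$.
Then
$$\liminf_{n\to\infty}\frac{k_n}{n}\geq\lambda\bigl(\|a\|+\|b\|\bigr)\qquad\text{and}\qquad\liminf_{n\to\infty}\frac{g_n}{n}\geq\lambda\|a\|.$$
\end{Thm}

\begin{proof}
Suppose $k_n\leq\gamma n$ for infinitely many $n$, where $\gamma<\lambda(\|a\|+\|b\|)$.
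Choose $0<c<1$ with
$$2\gamma\leq(2-c)\,\lambda\bigl(\|a\|+\|b\|\bigr),$$
and choose $K\geq\max\{2,\,2\gamma/(\lambda\|a\|)\}$.
Every integer-valued function satisfying the inequality in Proposition \ref{limit} then lies in $\mathcal{X}\cup\mathcal{Y}$.
Fix $\delta$ as in Lemma \ref{background}.

The fibers of $\alpha_n$ and $\beta_n$ have area $O(n)$.
Choose $C_0\geq4\pi\gamma$ so that the sweep-outs given by Lemma \ref{bundle} for both fibrations have areas at most $C_0n$.
By Proposition \ref{limit}, the following holds for all large $n$:
\begin{quote}
$(*)$ If $u$ is bounded by a map of area at most $C_0n$ from a surface of genus at most $\gamma n$, then $\bar u\in\mathcal{X}^\delta\cup\mathcal{Y}^\delta$.
\end{quote}
Indeed, a sequence of exceptions would have a limit in $\mathcal{X}\cup\mathcal{Y}$, after adding integers.

Take a large $n$ with $k_n\leq\gamma n$.
Order the stabilizations of $\Sigma_n$ and $T_n$ of genus $k_n$ so that they are isotopic as ordered splittings.
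Lemma \ref{bundle} applies to either order, and gives sweep-outs $\{H_s\}$ and $\{G_s\}$ for them.
Join these by a family $H_{\tau,s}$ as in Lemma \ref{family}.
Write $u_\sigma(H)$ for the functions of Lemma \ref{harmonic}.
By part (4) of that lemma, we may choose the two ends of the family so thin that all the associated functions $\bar u_\sigma$ are within $\delta$ of $0$ and of $1$, respectively.

On the rectangle $[0,3]\times[s_0,1-s_0]$ define
$$
u(\tau,s)=\begin{cases}
u_\tau(H_s)&\text{if }0\leq\tau\leq1,\\
u_1(H_{\tau-1,s})&\text{if }1\leq\tau\leq2,\\
u_{3-\tau}(G_s)&\text{if }2\leq\tau\leq3.
\end{cases}
$$
This family is continuous in $L^1$.
Each member is bounded by a map from a surface of genus $k_n$, and that map has area at most $C_0n$.
In the middle part, the area bound follows from $4\pi(k_n-1)\leq C_0n$.
In the outer parts, it follows from the area bound for the two sweep-outs.
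By $(*)$, the functions $\bar u(\tau,s)$ lie in $\mathcal{X}^\delta\cup\mathcal{Y}^\delta$.

The bottom and top sides satisfy condition (1) of Lemma \ref{square}.
On the left side, $u(0,s)$ is the indicator function of $H_s$.
By Lemma \ref{bundle}, $\bar u(0,s)$ is within $O(1/n)$ of the indicator function of a vertical band in $\T$.
That function has $V_y=0$ and $V_x\leq2$, so it belongs to $\mathcal{Y}$.
In the same way, the right side is within $O(1/n)$ of indicator functions of horizontal bands, which belong to $\mathcal{X}$.
Thus condition (2) also holds for large $n$.
This contradicts Lemma \ref{square} and proves the first inequality.

For the second, suppose $g_n\leq\gamma n$ for infinitely many $n$, where $\gamma<\lambda\|a\|$.
Choose $0<c<1$ with $2\gamma\leq(2-c)\lambda\|a\|$, put $K=2$ and $C_0=4\pi\gamma$, and fix $\delta$ as before.
Every limit in Proposition \ref{limit} now has $V_x+V_y\leq2-c$.
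So $(*)$ holds for large $n$ with $\mathcal{X}^\delta\cap\mathcal{Y}^\delta$ in place of the union.
Apply $\bar u_1$ to a sweep-out of a minimal genus splitting.
The result is a path in $\mathcal{X}^\delta\cap\mathcal{Y}^\delta$ from the $\delta$-ball about $0$ to the $\delta$-ball about $1$.
This contradicts Lemma \ref{background}.
\end{proof}

\end{document}
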